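\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newlist{parts}{enumerate}{1}
\setlist[parts]{label=(\alph*)}
\newlist{tfae}{enumerate}{1}
\setlist[tfae]{label=(\roman*)}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\bS}{\mathbf\Sigma}
\newcommand{\bP}{\mathbf\Pi}
\newcommand{\tp}{\mathsf{tp}}
\newcommand{\Tp}{\mathsf{Tp}}

\begin{document}
\title{The theory of the Borel hierarchy is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
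\maketitle

\begin{abstract}
The Boolean algebra of Borel subsets of the Cantor space, equipped with a predicate for every finite level of the Borel hierarchy, has a decidable first-order theory. The lattices of $\bS^0_\xi$ sets for $3\le\xi<\omega_1$ share a single decidable theory. Under a large cardinal hypothesis, this is also the theory of the lattice of coanalytic sets.
\end{abstract}

\section{Introduction}
Answering a question of Grzegorczyk \cite{Grz51}, Rabin deduced from his tree theorem that the lattice of closed subsets of the real line has a decidable theory. His method reaches the second level of the Borel hierarchy: the lattice of $F_\sigma$ subsets of the Cantor space $\C=2^\N$, with the closed sets distinguished, is decidable \cite[Section 2]{Rab69}. The method does not reach the third level, because a set of branches defined in S2S from sets of nodes is always a Boolean combination of $F_\sigma$ sets. To our knowledge, decidability of the lattice of $\bS^0_\xi$ sets has remained open for every $\xi\ge3$. We settle this problem, and we can treat the levels simultaneously.

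\begin{theorem}\label{main}
The first-order theory of the Boolean algebra of Borel subsets of $\C$, with a predicate for each of the classes $\bS^0_1,\bS^0_2,\bS^0_3,\dots$, is decidable. For $3\le\xi<\omega_1$, the lattices $(\bS^0_\xi(\C),\subseteq)$ all have the same decidable theory.
\end{theorem}

Some restriction on the sets is necessary, since the monadic theory of the topology of $\C$ is undecidable \cite{She75,GS82}. The space matters too: the lattice of open subsets of the plane is undecidable \cite{Grz51}. See \cite{KS17} for lattices of open sets in further spaces.

The closest earlier result is Manthe's theorem that the monadic theories of $(\R,\le)$ and $(\C,\le)$ are decidable when the quantifiers range over Borel sets \cite{Man24}. It covers the predicates $\bS^0_1$ and $\bS^0_2$ of Theorem~\ref{main}, but no others. Indeed, Manthe also proves that the Boolean combinations of $F_\sigma$ sets form an elementary substructure. A formula defining $\bS^0_\xi$ for some $\xi\ge3$ would hold of all sets in this substructure, and therefore of all Borel sets. Subsequent work \cite{BCMP26} studies a different expansion, by the tree of finite strings.

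We build on the central idea of \cite{Man24}. There, Baire category describes a sufficiently uniform tuple of sets by the nested Cantor sets inside it, and a separation game shows that either such Cantor sets exist or the tuple has a simple decomposition. We associate a separation game with every finite configuration of Borel classes. The outcomes of finitely many of these games, together with one Baire category datum, then determine the truth of a given formula on uniform tuples.

Only a few closure properties of the Borel classes are needed. They are collected in the notion of a \textbf{tower} in Section~\ref{conseq}, and we prove the following more general statement.

\begin{theorem}\label{general}
There is an algorithm with the following property. Given $n\ge2$ and a sentence $\varphi$ in the language of Boolean algebras with $n$ unary predicates, it returns the truth value of $\varphi$ in $(\mc B(\C),\Gamma_1(\C),\dots,\Gamma_n(\C))$ for every tower $(\Gamma_1,\dots,\Gamma_n,\mc B)$. In particular, this value does not depend on the tower.
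\end{theorem}

Section~\ref{prelim} fixes notation. Section~\ref{terms} develops a calculus of terms, using only lattice operations. Section~\ref{games} contains the games, and Section~\ref{uniform} the Baire category arguments. Section~\ref{types} assembles the decision procedure.

\subsection{Proof outline}
We replace tuples of sets by labelings, that is, maps to a finite set. A term is a finite nested tree of labels, with one layer of nesting for each Borel class. A labeled space \emph{avoids} a term if it has a decomposition prescribed by the term. For instance, there is a term that is avoided exactly when the points labeled $a$ can be separated from those labeled $b$ by a $\bS^0_3$ set. Another is avoided exactly when this becomes possible after removing an $F_\sigma$ set that contains no point labeled $c$.

An existential quantifier asks for a refinement of the labeling that avoids some terms and does not avoid others. We treat the two demands separately. A refinement avoiding given terms exists if and only if the original labeling avoids a computable finite set of terms (Proposition~\ref{projection}). For the other demand, a game produces a nowhere dense compact set with a refinement that does not avoid a given term and is otherwise as simple as possible (Proposition~\ref{blocks}).

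On a Cantor set that looks the same in every open subset, we combine the two by inserting these compact sets densely into the first refinement (Proposition~\ref{unifrefine}). Finally, the composition method reduces arbitrary labelings to such uniform ones (Proposition~\ref{compute}).

Several ingredients are borrowed. Nested labeled trees and their comparison come from the Wadge theory of partitions \cite{Her93,Sel12,KM19}. Our game extends the separation game of \cite{Man24} by moves modeled on the games for perfect and superperfect sets \cite{Dav64,Kec77}. For a single Borel class, dichotomies of this kind are due to Wadge and to Louveau and Saint Raymond \cite{LSR87}. The dense insertion adapts the uniform sums of \cite{Man24}. Section~\ref{types} is a topological form of Shelah's method \cite{She75}; see also \cite{Gur77}. We prove the versions that we need, and we use neither Rabin's nor Manthe's decidability theorem.

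\subsection{Consequences}\label{conseq}
A \textbf{class} $\Gamma$ assigns to each subspace $Y\subseteq\C$ a family $\Gamma(Y)$ of subsets of $Y$ that contains $\emptyset$ and $Y$ and is closed under finite intersections and countable unions. We require that $\Gamma(Y)$ consist of the traces on $Y$ of the members of $\Gamma(\C)$, and that $\Gamma$ be closed under continuous preimages.

The class has the \textbf{reduction property} if any $U_1,\dots,U_r\in\Gamma(Y)$ can be shrunk to pairwise disjoint members of $\Gamma(Y)$ with the same union. A \textbf{universal set} is a member of $\Gamma(\C\times\C)$ whose sections are all members of $\Gamma(\C)$ and exhaust it. Here $\C\times\C$ is identified with $\C$.

\begin{definition}\label{tower}
A \textbf{tower} is a sequence of classes $\Gamma_1,\dots,\Gamma_n,\Gamma_{n+1}=\mc B$ with $n\ge2$ such that
\begin{parts}
\item $\Gamma_1=\bS^0_1$ and $\Gamma_2=\bS^0_2$, each $\Gamma_{m+1}$ contains the members of $\Gamma_m$ and their complements, and $\mc B$ is closed under complements;
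\item for $2\le m\le n$, the class $\Gamma_m$ has the reduction property and a universal set;
\item every $A\in\mc B(\C)$ has the Baire property, and the game with moves in $M$ and payoff $f^{-1}(A)$ is determined whenever $M$ is a discrete space of size at most $2^{\aleph_0}$ and $f\colon M^\N\to\C$ is continuous.
\end{parts}
\end{definition}

For $3\le\xi_3<\dots<\xi_n<\omega_1$, the classes $\bS^0_1,\bS^0_2,\bS^0_{\xi_3},\dots,\bS^0_{\xi_n}$ and the Borel sets form a tower. Part (b) is \cite[22.3, 22.16]{Kec95}, and the determinacy in (c) is Martin's theorem for Borel games on an arbitrary set \cite[20.5]{Kec95}. A sentence mentions only finitely many predicates, so Theorem~\ref{general} implies Theorem~\ref{main}. It also covers transfinite levels.

\begin{corollary}
Equip the Borel subsets of $\C$ with predicates for all $\bS^0_\xi$, $1\le\xi<\omega_1$. The truth of a sentence is invariant under increasing substitutions of the indices $\xi\ge3$ by other such indices, and it is computable from the sentence and the order of its indices.
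\end{corollary}

\begin{corollary}
Theorem~\ref{main} holds for the Baire space. Its second assertion also holds for $\R$.
\end{corollary}
\begin{proof}
A Borel subset of $\C$ is countable if and only if all its Borel subsets are $F_\sigma$. So we can quantify over complements of countable dense sets. These are homeomorphic to the Baire space, and their Borel classes consist of traces. A homeomorphism from the irrationals onto such a complement extends to a bijection $\R\to\C$. This bijection preserves $\bS^0_\xi$ for $\xi\ge3$ in both directions.
\end{proof}

\begin{corollary}[Infinitely many Woodin cardinals]
The lattices of $\bP^1_{2k+1}$ subsets and of $\bS^1_{2k+2}$ subsets of $\C$ are elementarily equivalent to $\bS^0_3(\C)$. In particular, the lattice of analytic sets has a decidable theory.
\end{corollary}
\begin{proof}
Let $\Gamma$ be one of these classes and let $l$ be large. We check that $(\bS^0_1,\bS^0_2,\Gamma,\mathbf\Delta^1_l)$ is a tower. By \cite{MS89}, every projective set is $(2^{\aleph_0})^+$-homogeneously Suslin. This property passes to continuous preimages in $M^\N$ and implies determinacy for $\#M\le2^{\aleph_0}$. Projective determinacy gives the Baire property and the reduction property, and universal sets exist in $\mathsf{ZFC}$ \cite[Sections 37--39]{Kec95}. The lattice of analytic sets is dual to that of $\bP^1_1$ sets.
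\end{proof}

\subsection{The real line}
We do not prove the first assertion of Theorem~\ref{main} for $\R$. The open subsets of $\R$ define betweenness, so one would have to control the labels at the endpoints of the gaps of every Cantor set. This is done for $n=2$ in \cite{Man24}, and we leave the case $n>2$ open.

\section{Notation and prerequisites}\label{prelim}
We work in $\mathsf{ZFC}$ and fix a tower $(\Gamma_1,\dots,\Gamma_n,\mc B)$. All algorithms below take $n$ as an input and use no other information about the tower.

A \textbf{space} is a subspace of $\C$, with the usual metric. A \textbf{Cantor set} is a nonempty compact space without isolated points. Every Cantor set is homeomorphic to $\C$. For a finite binary string $s$, let $[s]\subseteq\C$ be its cone of infinite extensions.

A \textbf{labeling} of a space $Y$ is a map $P\colon Y\to I$ to a nonempty finite set, with fibers in $\mc B(Y)$. Subsets carry the restricted labeling. A label is \textbf{omitted} if its fiber is empty and \textbf{realized} otherwise. A \textbf{refinement} of $P$ along $\pi\colon J\to I$ is a labeling $Q$ with $\pi\circ Q=P$. Labelings on the parts of a countable partition into members of $\mc B(Y)$ combine to a labeling of $Y$.

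\subsection{Topology}
A \textbf{null family} is a countable, possibly finite, family of nonempty sets such that for each $\varepsilon>0$ only finitely many have diameter above $\varepsilon$. Its \textbf{accumulation set} consists of the points all of whose neighborhoods include infinitely many members. This set is closed. In a compact space it is nonempty if and only if the family is infinite. Every open subset of a compact space can be partitioned into a null family of clopen sets.

\begin{fact}\label{distribute}
Suppose that the accumulation set $Z$ of a null family in a compact space is the union of nonempty closed sets $Z_1,\dots,Z_l$, where $l\ge1$. Then the family splits into $l$ subfamilies with accumulation sets $Z_1,\dots,Z_l$.
\end{fact}
\begin{proof}
Choose pairs $(i_k,z_k)_{k\in\N}$ such that, for each $i$, the points $z_k$ with $i_k=i$ run through a dense subset of $Z_i$ with infinite repetition. Choose distinct members within distance $2^{-k}$ of $z_k$, and put the $k$-th one into subfamily $i_k$. Put every other member into a subfamily $i$ for which $Z_i$ is nearest. By compactness the distances of the members from $Z$ tend to $0$, so subfamily $i$ accumulates exactly at $Z_i$.
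\end{proof}

\subsection{Types}
A \textbf{prefix} over $I$ of length $k$ is a sequence $p=(\pi_1,\dots,\pi_k)$ of surjections $\pi_j\colon I_j\to I_{j-1}$ of finite sets with $I_0=I$. For $k>0$, write $p'=(\pi_2,\dots,\pi_k)$. Let $Y$ be compact and $P\colon Y\to I$ a labeling. We define the \textbf{$p$-type} $\tp_p(Y,P)$ by recursion on $k$.
\begin{itemize}
\item For $k=0$, it records the realized labels and the pairs $(m,H)$ with $m\le n$ and $H\subseteq I$ such that $P^{-1}(H)\in\Gamma_m(Y)$. We call this the \textbf{atomic type}.
\item For $k>0$, it is the set of all $\tp_{p'}(Y,Q)$ for refinements $Q$ of $P$ along $\pi_1$.
\end{itemize}
Let $\Tp_p$ be the finite set of formally possible $p$-types. For $k>0$, it consists of the nonempty subsets of $\Tp_{p'}$.

\begin{fact}\label{typefacts}
\begin{parts}
\item To prove Theorem~\ref{general}, it suffices to compute $\tp_p(\C,P)$ from $p$, for $P$ the labeling by a one-element set.
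\item There is a computable operation $+$ on $\Tp_p$ that gives the type of the union of two disjoint compact spaces from their types.
\item For $\rho\colon\hat I\to I$ and a prefix $p$ over $I$, we can compute a prefix $\rho^*p$ over $\hat I$ of the same length such that $\tp_p(Y,\rho\circ P)$ is computable from $\tp_{\rho^*p}(Y,P)$.
\item The atomic type is computable from the $p$-type.
\end{parts}
\end{fact}
\begin{proof}
For (a), put the sentence into prenex form and use $I_j=\{0,1\}^j$ with the projections. Parts (b)--(d) are recursions on the length. In (b), the two spaces are refined independently. In (c), use the fiber products $\hat I\times_II_j$, so that refinements of $P$ correspond bijectively to refinements of $\rho\circ P$. In (d), take any element of the type, compute its atomic type and apply $\pi_1$ to the labels.
\end{proof}

\section{Avoiding terms}\label{terms}
\subsection{Terms}
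\begin{definition}
Let $I$ be a finite set. We define \textbf{terms} over $I$ of \textbf{level} $m\in\{2,\dots,n+1\}$.
\begin{itemize}
\item The terms of level $n+1$ are the labels $a\in I$.
\item Let $m\le n$ and $r\ge0$. If $S$ has level $m+1$ and $T_1,\dots,T_r$ have level $m$, then $(S;T_1,\dots,T_r)$ is a term of level $m$, with \textbf{root} $S$ and \textbf{children} $T_i$.
\item For $a\in I$ there is an additional term $a^\bullet$ of level $2$, called a \textbf{point pattern}.
\end{itemize}
A \textbf{pattern} is a term of level $2$. For $\pi\colon J\to I$ and a term $T$ over $J$, let $\pi T$ be the result of applying $\pi$ to all labels.
\end{definition}

\begin{definition}
Let $P\colon Y\to I$ be a labeling.
\begin{itemize}
\item $Y$ \textbf{avoids} $a$ if $P^{-1}(a)$ is countable. It \textbf{has shape} $a$ if all its points have label $a$.
\item $Y$ avoids $a^\bullet$ if $P^{-1}(a)$ is empty. It has shape $a^\bullet$ if it is countable and has shape $a$.
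\item $Y$ avoids the term $(S;T_1,\dots,T_r)$ of level $m$ if there are \textbf{witnesses} $U_1,\dots,U_r\in\Gamma_m(Y)$ such that each $U_i$ avoids $T_i$ and $Y\setminus\bigcup_iU_i$ avoids $S$. Having shape $(S;T_1,\dots,T_r)$ is defined by the same clause, with ``has shape'' in place of ``avoids''.
\end{itemize}
To avoid a set of terms means to avoid each member.
\end{definition}

Both notions are invariant under label-preserving homeomorphisms. Neither changes when $S$ is replaced by the childless term $(S;)$. We use this to regard a term as a term of any lower level.

\begin{lemma}\label{basic}
Let $T$ be a term of level $m$.
\begin{parts}
\item Avoiding $T$ and having shape $T$ hold for $\emptyset$ and pass to subsets.
\item Each of these two properties holds for $Y$ if $Y$ is a countable union of members of $\Gamma_m(Y)$ that have it.
\item If $U\in\Gamma_m(Y)$ avoids $T$ and $Y\setminus U$ avoids the root of $T$, then $Y$ avoids $T$.
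\item $Y$ avoids $T$ if it avoids the root or a child of $T$, or if it omits a label occurring in $T$. If $Y$ has shape $T$, then all its realized labels occur in $T$.
\item Countable spaces avoid $T$ unless $T$ is a point pattern. For $m\ge3$, avoiding $T$ is preserved by adding or relabeling countably many points.
\item If $(Y,Q)$ has shape $T$, then $(Y,\pi\circ Q)$ has shape $\pi T$. If $(Y,\pi\circ Q)$ avoids $\pi T$, then $(Y,Q)$ avoids $T$.
\end{parts}
\end{lemma}
\begin{proof}
Parts (a) and (f) are immediate by induction on $T$.

Part (b) is clear for labels and point patterns. Let $T=(S;T_1,\dots,T_r)$ and $Y=\bigcup_jY_j$, with witnesses $U_{ij}$ for $Y_j$. These lie in $\Gamma_m(Y)$. By induction, $U_i=\bigcup_jU_{ij}$ has the property for $T_i$. The remainder $R=Y\setminus\bigcup_iU_i$ is the union of the sets $R\cap Y_j\in\Gamma_{m+1}(R)$. Each has the property for $S$ by (a), and so $R$ has it by induction.

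For (c), keep the witnesses $U_i$ for $U$. The remainder $R=Y\setminus\bigcup_iU_i$ is the union of $R\cap U$ and $R\setminus U$. Both lie in $\Gamma_{m+1}(R)$ and avoid the root, so (b) applies.

For the first claim in (d), take each witness to be $\emptyset$ or $Y$. The other claims in (d), and the first claim in (e), follow by induction. The second claim in (e) then follows from (a) and (b), as countable sets and their complements lie in $\Gamma_3$.
\end{proof}

\begin{lemma}\label{atomic}
For $2\le m\le n$ and $H\subseteq I$, we can compute a finite set of patterns that $(Y,P)$ avoids if and only if $P^{-1}(H)\in\Gamma_m(Y)$.
\end{lemma}
\begin{proof}
For $a\in H$ and $b\notin H$, take $(a;b^\bullet)$ if $m=2$, and the term $(a;b)$ of level $m$ otherwise. This term is avoided if and only if some $U_{ab}\in\Gamma_m(Y)$ includes $P^{-1}(a)$ and is disjoint from $P^{-1}(b)$. Indeed, we may add countably many points to a witness, and for $m\ge3$ we may also remove countably many. If all $U_{ab}$ exist, then $P^{-1}(H)=\bigcup_a\bigcap_bU_{ab}$. Conversely, $P^{-1}(H)$ can serve as every $U_{ab}$.
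\end{proof}

\subsection{Comparing terms}
\begin{definition}
We define a computable relation $B\preceq A$ between terms of the same level.
\begin{itemize}
\item For labels, $b\preceq a$ if $b=a$.
\item $b^\bullet\preceq A$ if $b$ occurs in $A$. If $B$ is not a point pattern, then $B\not\preceq a^\bullet$.
\item Let $B=(S;B_1,\dots,B_q)$ and $A=(S';A_1,\dots,A_r)$. Then $B\preceq A$ if either $B\preceq A_j$ for some $j$, or $S\preceq S'$ and $B_i\preceq A$ for all $i$.
\end{itemize}
\end{definition}

If $B\preceq A_j$ for a child $A_j$ of $A$, then $B\preceq A$, also when $B$ is a point pattern. By induction it follows that $\preceq$ is reflexive.

\begin{lemma}\label{compare}
\begin{parts}
\item If $B\preceq A$ and $Y$ avoids $B$, then $Y$ avoids $A$.
\item If $B\not\preceq A$ and $Y$ has shape $A$, then $Y$ avoids $B$.
\end{parts}
\end{lemma}
\begin{proof}
We use induction on the total size of $A$ and $B$. The cases of labels and point patterns follow from the definitions and Lemma~\ref{basic}(d),(e). So let $A$ and $B$ be as in the third clause.

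(a) If $B\preceq A_j$, then $Y$ avoids $A_j$ and hence $A$. Otherwise $S\preceq S'$ and all $B_i\preceq A$. By induction, the witnesses for $B$ avoid $A$ and the remainder avoids $S'$. Apply Lemma~\ref{basic}(b),(c).

(b) If some $B_i\not\preceq A$, then $Y$ avoids $B_i$ and hence $B$. Otherwise $S\not\preceq S'$. Also $B\not\preceq A_j$ for all $j$. By induction, the witnesses for shape $A$ avoid $B$ and the remainder avoids $S$. Again apply Lemma~\ref{basic}(b),(c).
\end{proof}

\subsection{Avoiding refinements}
\begin{proposition}\label{projection}
Let $\pi\colon J\to I$ be surjective and let $\mc T$ be a finite set of terms over $J$ of level $m$. We can compute a finite set $\mc T^\pi$ of terms over $I$ of level $m$ with the following property. A labeling $P\colon Y\to I$ has a refinement along $\pi$ avoiding $\mc T$ if and only if $(Y,P)$ avoids $\mc T^\pi$.
\end{proposition}
\begin{proof}
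We use downward recursion on $m$. For $m=n+1$, take the labels $a$ with $\pi^{-1}(a)\subseteq\mc T$. These must have countable fibers, and every other label can be lifted to a label outside $\mc T$.

For $m\le n$, we use a further recursion on the number of iterated children of members of $\mc T$ that are not in $\mc T$. Let $B_1,\dots,B_r$ list the children of members of $\mc T$ that are not in $\mc T$. Put $J_0=\{b\mid b^\bullet\in\mc T\}$, which is empty unless $m=2$. Let $\mc R$ be the set of terms of level $m+1$ consisting of the labels in $J_0$ and the roots of those members of $\mc T$ that have no child in $\mc T$. The sets $\mc R^\pi$ and $\mc O_i=(\mc T\cup\{B_i\})^\pi$ are already defined. Set
\[
\mc T^\pi=\{a^\bullet\mid a\notin\pi(J\setminus J_0)\}\cup\{(S;T_1,\dots,T_r)\mid S\in\mc R^\pi,\ T_i\in\mc O_i\}.
\]
We show that the following are equivalent.
\begin{tfae}
\item $P$ has a refinement avoiding $\mc T$.
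\item $P$ takes values in $\pi(J\setminus J_0)$, and there are $W_1,\dots,W_r\in\Gamma_m(Y)$ such that each $W_i$ avoids $\mc O_i$ and $R=Y\setminus\bigcup_iW_i$ avoids $\mc R^\pi$.
\item $(Y,P)$ avoids $\mc T^\pi$.
\end{tfae}

(i)$\Rightarrow$(ii). Fix a refinement avoiding $\mc T$, and witnesses for each member of $\mc T$. Let $W_i$ be the union of all witnesses that correspond to a child equal to $B_i$. With the refined labels, $W_i$ avoids $\mc T\cup\{B_i\}$ by Lemma~\ref{basic}(a),(b). If a member of $\mc T$ has no child in $\mc T$, then all its witnesses are disjoint from $R$, so $R$ avoids its root. The labels in $J_0$ are omitted. Thus $R$ avoids $\mc R$, and (ii) follows by recursion.

(ii)$\Rightarrow$(i). By reduction we may assume that the $W_i$ are disjoint. Refine $P$ on $W_i$ so as to avoid $\mc T\cup\{B_i\}$, and on $R$ so as to avoid $\mc R$. Only countably many points now have labels in $J_0$, and they lie in $R$. Give them other preimages under $\pi$, chosen outside $J_0$. By Lemma~\ref{basic}(e), $R$ still avoids $\mc R$.

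The resulting labeling of $Y$ avoids the point patterns in $\mc T$. We show by induction on $B$ that it avoids every other $B\in\mc T$. If $B$ has a child in $\mc T$, use Lemma~\ref{basic}(d). Otherwise $\bigcup_iW_i$ avoids $B$ and $R$ avoids the root of $B$, so Lemma~\ref{basic}(c) applies.

(ii)$\Rightarrow$(iii). Use the $W_i$ as witnesses.

(iii)$\Rightarrow$(ii). Fix witnesses for all terms $(S;T_1,\dots,T_r)\in\mc T^\pi$. For $T\in\mc O_i$, let $V_{iT}$ be the union of the $i$-th witnesses of those terms with $T_i=T$. It avoids $T$. Hence $W_i=\bigcap_{T\in\mc O_i}V_{iT}$ avoids $\mc O_i$, where an empty intersection is $Y$. The remainder $R$ is the union of the finitely many sets
\[
R\setminus(V_{1T_1}\cup\dots\cup V_{rT_r}),\qquad(T_1,\dots,T_r)\in\mc O_1\times\dots\times\mc O_r.
\]
Each lies in $\Gamma_{m+1}(R)$ and avoids every $S\in\mc R^\pi$. So $R$ avoids $\mc R^\pi$ by Lemma~\ref{basic}(b).
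\end{proof}

\section{Separation games}\label{games}
\subsection{Test labelings}
The classes above $\Gamma_2$ enter the game through the following diagonal construction.

\begin{lemma}\label{test}
Let $S$ be a term over $J$ of level at least $3$. There is a labeling $\Omega\colon\C\to J$ that does not avoid $S$ and has the following properties for every continuous $g\colon Y\to\C$.
\begin{parts}
\item $(Y,\Omega\circ g)$ has shape $S$.
\item If $\pi\colon J\to I$, and a labeling $P\colon Y\to I$ satisfies $P(y)\ne\pi(\Omega(g(y)))$ for all $y$, then $(Y,P)$ avoids $\pi S$.
\end{parts}
\end{lemma}
\begin{proof}
Let $E$ be the finite set of all occurrences in $S$ of a subterm as a child, including occurrences inside roots. Let $m(e)$ be the level of $e\in E$. A \textbf{scheme} is a family $(U_e)_{e\in E}$ with $U_e\in\Gamma_{m(e)}(\C)$. A \textbf{descent} of $z\in\C$ along a scheme starts at $S$. From a compound term it passes to any child $e$ with $z\in U_e$, or to the root if there is no such child. It ends at a label.

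Suppose that a labeling of $\C$ avoids $S$. Choose witnesses at all stages of the definition and extend them to $\C$. This gives a scheme such that, for all but countably many $z$, no descent of $z$ ends at the label of $z$.

Using universal sets and a homeomorphism $\C\cong\C^E\times\C$, choose $\mc U_e\in\Gamma_{m(e)}(\C\times\C)$ such that every scheme equals the family of sections $((\mc U_e)_z)_e$ for uncountably many $z$. Put $D_e=\{z\mid(z,z)\in\mc U_e\}$. Apply reduction to the sets belonging to the children of each subterm occurrence, obtaining a scheme $(D'_e)_e$. Every $z$ has a unique descent along $(D'_e)_e$, and this is also a descent along $(D_e)_e$. Let $\Omega(z)$ be its last label.

If $\Omega$ avoided $S$, we could take a scheme $(U_e)_e$ as above and a nonexceptional $z$ whose sections give this scheme. Then $z\in U_e$ if and only if $z\in D_e$. So a descent of $z$ along $(U_e)_e$ ends at $\Omega(z)$, a contradiction.

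For (a) and (b), use the traces of the sets $g^{-1}(D'_e)$ as witnesses at all stages. On the set assigned in this way to an occurrence of a label $b$, the map $\Omega\circ g$ is constantly $b$, and $P$ omits $\pi(b)$.
\end{proof}

\subsection{Constructing blocks}
Let $A$ be a pattern. An \textbf{$A$-block} is a labeled compact space that has shape $A$ and does not avoid $A$. By Lemma~\ref{compare}, an $A$-block avoids a pattern $B$ if and only if $B\not\preceq A$.

\begin{proposition}\label{blocks}
Let $P\colon X\to I$ be a labeling of a Cantor set, let $\pi\colon J\to I$ be a map and let $A$ be a pattern over $J$. If $X$ does not avoid $\pi A$, then there are a nowhere dense compact $C\subseteq X$ and a refinement $Q$ of $P|_C$ along $\pi$ such that $(C,Q)$ is an $A$-block.
\end{proposition}
\begin{proof}
We use induction on $A$ and assume $X=\C$. For a point pattern, a single point suffices. Let $A=(S;A_1,\dots,A_r)$, and take $\Omega$ for $S$ from Lemma~\ref{test}.

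As in \cite{Man24}, the players are called Pathfinder and Separator. Each round replaces the current string $s$, initially empty, by a proper extension. The rounds cycle through the kinds $0,1,\dots,r$.
\begin{itemize}
\item In a round of kind $0$, Pathfinder plays incomparable extensions $t_0,t_1$ of $s$ with $[t_0]\cup[t_1]\ne[s]$. Separator chooses a bit $j$, and the new string is $t_j$.
\item In a round of kind $i>0$, Pathfinder plays a compact $D\subseteq[s]$ on which $P$ can be refined to an $A_i$-block. She also plays a set $\Phi$ of extensions of $s$. Each $t\in\Phi$ must be minimal with $[t]\cap D=\emptyset$, and $D$ must lie in the closure of $\bigcup_{t\in\Phi}[t]$. Separator chooses the new string from $\Phi$.
\end{itemize}
The first player to make an illegal move loses. A legal play determines the union $y\in\C$ of its strings, called its \textbf{outcome}, and the sequence $x\in\C$ of Separator's bits. Pathfinder wins it if $P(y)=\pi(\Omega(x))$. There are at most $2^{\aleph_0}$ moves, and the data deciding the winner depend continuously on the play. So the game is determined by Definition~\ref{tower}(c).

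We note a consequence of the rules for $D$ and $\Phi$:
\begin{equation}\label{fringe}
\text{every cone that meets $D$ includes $[t]$ for some $t\in\Phi$.}
\end{equation}
Indeed, such a cone meets some $[t]$, and it cannot lie inside $[t]$ because $[t]\cap D=\emptyset$.

\medskip\noindent\emph{Case 1: Separator has a winning strategy.}
We show that $\C$ avoids $\pi A$, contrary to the assumption. We select countably many positions that follow his strategy, starting with the empty one. At a selected position $q$ with string $s_q$, the strategy has only countably many possible replies. A reply consists of a new string and, in kind $0$, a bit. For each reply fix one legal move of Pathfinder that provokes it, and select the resulting position. Let $R_q$ be the closed set obtained from $[s_q]$ by removing the cones of all replies.

If the next round has kind $0$, then $R_q$ has at most one point. Otherwise, long initial segments of two of its points would be a legal move, and the cone of the reply would meet $R_q$.

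If the next round has kind $i>0$, let $K_q$ be the perfect kernel of $R_q$. We claim that $K_q$ avoids $\pi A_i$. If not, $K_q$ is a Cantor set. By induction it has a relatively nowhere dense compact subset $D$ that can be refined to an $A_i$-block. Let $\Phi$ consist of those strings $t$, minimal with $[t]\cap D=\emptyset$, whose cone meets $K_q$. These strings extend $s_q$, and their cones cover $K_q\setminus D$, whose closure includes $D$. So $(D,\Phi)$ is legal. The cone of the reply meets $R_q$, which is impossible.

Let $U_i$ be the union of the $K_q$ of kind $i$. This is an $F_\sigma$ set avoiding $\pi A_i$. Put $Y=\C\setminus\bigcup_qR_q$. For $y\in Y$, move through the selected positions by always taking the first reply, in a fixed enumeration, whose cone contains $y$. This gives a legal play with outcome $y$. Its bit sequence $g(y)$ depends continuously on $y$. Separator wins the play, so $P(y)\ne\pi(\Omega(g(y)))$.

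By Lemma~\ref{test}(b), $Y$ avoids $\pi S$. The set $\C\setminus\bigcup_iU_i$ exceeds $Y$ by countably many points, so it also avoids $\pi S$ by Lemma~\ref{basic}(e). Thus $\C$ avoids $\pi A$.

\medskip\noindent\emph{Case 2: Pathfinder has a winning strategy.}
Consider the countably many legal positions that follow her strategy. Let $C_k$ be the union of the sets $D$ played in the first $k$ rounds and the cones of the positions reached after $k$ rounds. All these sets are pairwise disjoint. We obtain $C_{k+1}$ from $C_k$ by replacing each cone by its closed subset $[t_0]\cup[t_1]$ or $D\cup\bigcup_{t\in\Phi}[t]$. This removes an open set, so all $C_k$ are closed.

Let $C=\bigcap_kC_k$. It is the disjoint union of all played sets $D$ and the set $G$ of outcomes. An outcome determines its play, and the bit sequence of this play defines a continuous map $g\colon G\to\C$. Define $Q$ on each $D$ by a refinement making it a block, and on $G$ by $\Omega\circ g$. Since the strategy is winning, $Q$ refines $P|_C$.

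The union of the sets $D$ of kind $i$ is $F_\sigma$ and has shape $A_i$ by Lemma~\ref{basic}(b). The set $G$ has shape $S$ by Lemma~\ref{test}(a). So $(C,Q)$ has shape $A$.

To see that $(C,Q)$ does not avoid $A$, let $V_i=\bigcup_kF_{ik}\subseteq C$ avoid $A_i$ for $1\le i\le r$, with all $F_{ik}$ closed. A set $D$ played in the $k$-th round of kind $i$ does not avoid $A_i$, so it is not included in $F_{ik}$. By \eqref{fringe}, Separator has a reply whose cone is disjoint from $F_{ik}$. Fix such a reply at each position. For $x\in\C$, let him use these replies and play the bits of $x$ in the rounds of kind $0$.

The outcome $h(x)$ depends continuously on $x$ and satisfies $g(h(x))=x$. Thus $h$ embeds $\C$ into $C\setminus\bigcup_iV_i$, and $Q\circ h=\Omega$. Since $\Omega$ does not avoid $S$, neither does $C\setminus\bigcup_iV_i$.

Finally, every cone that meets $C$ includes the cone of a position. This is clear if it meets $G$, and follows from \eqref{fringe} otherwise. Continuing the play, we may take a position whose next round has kind $0$. Its cone $[s]$ is not included in $C$, because $C\cap[s]\subseteq[t_0]\cup[t_1]$. Hence $C$ is nowhere dense.
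\end{proof}

\section{Uniform Cantor sets}\label{uniform}
\begin{definition}
Let $\mc F$ be a finite set of patterns. A labeled Cantor set $X$ is \textbf{$\mc F$-uniform} if some label $b$ has a comeager fiber, and every pattern in $\mc F$ is avoided either by $X$ or by no nonempty open subset of $X$. Its \textbf{profile} is the pair $(b,\mc S)$, where $\mc S$ is the set of patterns in $\mc F$ that $X$ does not avoid.
\end{definition}

Nonempty clopen subsets of an $\mc F$-uniform Cantor set are $\mc F$-uniform with the same profile. Every labeled Cantor set has an $\mc F$-uniform clopen subset. To find one, first use the Baire property to make a label comeager. Then pass to a nonempty clopen subset that avoids as many members of $\mc F$ as possible.

For the rest of this section, $\mc F$ is a finite set of patterns over $J$ that is closed under taking children, and $\pi\colon J\to I$ is surjective. For $b\in J$ and $\mc S\subseteq\mc F$, write $(b;\mc S)$ for the pattern with root $b$ whose children are the members of $\mc S$. Call the pair $(b,\mc S)$ \textbf{consistent} if
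\[
\mc S=\{B\in\mc F\mid B\preceq(b;\mc S)\}.
\]
This condition is decidable, and the inclusion $\subseteq$ always holds.

\begin{lemma}\label{consistent}
An $\mc F$-uniform Cantor set with profile $(b,\mc S)$ does not avoid $(b;\mc S)$, and its profile is consistent.
\end{lemma}
\begin{proof}
By uniformity, a closed subset avoiding a member of $\mc S$ is nowhere dense. So an $F_\sigma$ subset avoiding a member of $\mc S$ is meager. After removing finitely many such sets, uncountably many points with label $b$ remain. This proves the first claim. The second follows by Lemma~\ref{compare}(a).
\end{proof}

\begin{proposition}\label{unifsubset}
For a labeling $P\colon X\to I$ of a Cantor set, the following are equivalent.
\begin{tfae}
\item On some nowhere dense Cantor subset, $P$ has an $\mc F$-uniform refinement with profile $(b,\mc S)$.
\item The pair $(b,\mc S)$ is consistent and $X$ does not avoid $\pi(b;\mc S)$.
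\end{tfae}
\end{proposition}
\begin{proof}
Lemmas~\ref{consistent} and \ref{basic}(a),(f) give (i)$\Rightarrow$(ii).

Assume (ii). Add a new label $b'$ to $J$, set $\pi(b')=\pi(b)$ and put $A=(b';\mc S)$. Proposition~\ref{blocks} gives a nowhere dense $A$-block $C$ refining $P$. Remove from $C$ all relatively open subsets that avoid $A$, and call the remaining compact set $K$. By Lemma~\ref{basic}(b), the removed set avoids $A$, the set $K$ is nonempty, and no nonempty open subset of $K$ avoids $A$. Since singletons avoid $A$, the set $K$ is a Cantor set.

The witnesses that $K$ has shape $A$ omit $b'$, so they avoid $A$. Being $F_\sigma$, they are meager in $K$. Hence $b'$ is comeager in $K$. Moreover, no nonempty open subset of $K$ avoids a member of $\mc S$, by Lemma~\ref{basic}(d).

Now replace the label $b'$ by $b$. By Lemma~\ref{basic}(f), the last property persists and $K$ has shape $(b;\mc S)$. By consistency and Lemma~\ref{compare}(b), $K$ avoids $\mc F\setminus\mc S$.
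\end{proof}

\begin{proposition}\label{unifrefine}
A labeling $P\colon X\to I$ of a Cantor set has an $\mc F$-uniform refinement with profile $(b,\mc S)$ if and only if
\begin{parts}
\item $(b,\mc S)$ is consistent;
\item the label $\pi(b)$ is comeager;
\item no nonempty open subset of $X$ avoids $\pi T$ for any $T\in\mc S$; and
\item $X$ avoids $(\mc F\setminus\mc S)^\pi$.
\end{parts}
\end{proposition}
\begin{proof}
Necessity follows from Lemmas~\ref{consistent} and \ref{basic}(f) and Proposition~\ref{projection}.

Assume (a)--(d). By Proposition~\ref{projection}, there is a refinement $Q_0$ avoiding $\mc F\setminus\mc S$. Cover the points whose label is not $\pi(b)$ by closed nowhere dense sets $M_0,M_1,\dots$. Enumerate all pairs $(O_k,T_k)$ of a nonempty clopen subset of $X$ and a member of $\mc S$. Using (c) and Proposition~\ref{blocks}, choose recursively nowhere dense $T_k$-blocks
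\[
D_k\subseteq O_k\setminus(M_0\cup\dots\cup M_k\cup D_0\cup\dots\cup D_{k-1})
\]
whose labelings refine $P$. Put $M=\bigcup_jM_j\cup\bigcup_kD_k$. Let $Q$ be the block labeling on each $D_k$, let it equal $Q_0$ on the rest of $M$, and let it be $b$ outside $M$. Then $Q$ refines $P$, the label $b$ is comeager, and no nonempty open set avoids a member of $\mc S$.

It remains to show that $(X,Q)$ avoids every $B\in\mc F\setminus\mc S$. By consistency $B\not\preceq(b;\mc S)$. Hence $B\not\preceq T_k$, and so $D_k$ avoids $B$. Each $M_j$ meets only finitely many blocks, so $M_j\setminus\bigcup_kD_k$ is $F_\sigma$. It avoids $B$ by the choice of $Q_0$. By Lemma~\ref{basic}(b), the $F_\sigma$ set $M$ avoids $B$.

We finish by induction on $B$. If $B=c^\bullet$, then $c\ne b$, so $X\setminus M$ omits $c$ as well. If $B$ has a child outside $\mc S$, then $X$ avoids this child by induction, and hence avoids $B$. Otherwise every child of $B$ is $\preceq(b;\mc S)$, so the root $S$ of $B$ satisfies $S\not\preceq b$. Since $X\setminus M$ has shape $b$, it avoids $S$ by Lemma~\ref{compare}(b). Now Lemma~\ref{basic}(c) applies.
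\end{proof}

\section{Computing types}\label{types}
\subsection{Composition}
Let $(Y,P)$ be a labeled compact space, let $C\subseteq Y$ be closed, and partition $Y\setminus C$ into a null family of clopen \textbf{pieces}. Fix a prefix $p$. For $t\in\Tp_p$, let $Z_t\subseteq C$ be the accumulation set of the pieces of type $t$. Call the partition \textbf{$p$-recurrent} if every type of a piece occurs infinitely often. In this case, $t$ occurs if and only if $Z_t\ne\emptyset$. Define a labeling of $C$ by
\[
P^+(x)=(P(x),\{t\mid x\in Z_t\}).
\]

\begin{lemma}\label{composition}
From $p$ we can compute a prefix $p^+$ of the same length and a map $F_p\colon\Tp_{p^+}\to\Tp_p$ such that $\tp_p(Y,P)=F_p(\tp_{p^+}(C,P^+))$ for every $p$-recurrent partition.
\end{lemma}
\begin{proof}
We use recursion on the length of $p$. For length $0$, the realized labels of $P^+$ determine which types of pieces occur, and hence the realized labels of $Y$. For $m\ge2$, the set $P^{-1}(H)$ lies in $\Gamma_m(Y)$ if and only if its traces on $C$ and on all pieces lie in $\Gamma_m$. It is open if and only if these traces are relatively open and it is disjoint from every $Z_t$ for which $t$ realizes a label outside $H$. All this can be read off from the atomic type of $(C,P^+)$.

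Now let $p$ begin with $\pi\colon J\to I$. A refinement $Q$ of $P$ consists of independent refinements on $C$ and on the pieces. It assigns to each piece of $p$-type $t$ a $p'$-type $t'\in t$, and every such assignment is possible. Remove finitely many pieces so that every remaining pair $(t,t')$ occurs infinitely often. The accumulation sets $Z_{tt'}$ of the pieces with pair $(t,t')$ are closed and satisfy
\begin{equation}\label{cover}
\bigcup_{t'\in t}Z_{tt'}=Z_t\qquad\text{for all }t.
\end{equation}
The remaining partition is $p'$-recurrent for $Q$, with accumulation sets $\bigcup_tZ_{tt'}$. By recursion,
\begin{equation}\label{value}
\tp_{p'}(Y,Q)=u+F_{p'}\bigl(\tp_{(p')^+}(C,Q^+)\bigr),
\end{equation}
where $u$ is a finite, possibly empty, sum of elements of occurring types $t$.

Conversely, take any such $u$, any refinement of $P|_C$ and any closed sets satisfying \eqref{cover}. They arise from some $Q$. Indeed, by recurrence we can realize $u$ on finitely many pieces. We then distribute the other pieces of each type by Fact~\ref{distribute}.

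Let $\hat J$ be the set of pairs $(b,\Theta)$, where $b\in J$ and $\Theta$ is a set of pairs $(t,t')$ with $t'\in t\in\Tp_p$. Put
\[
\alpha(b,\Theta)=(\pi(b),\mathrm{pr}_1\Theta),\qquad\beta(b,\Theta)=(b,\mathrm{pr}_2\Theta).
\]
The map $\alpha$ is surjective. A refinement $\hat Q$ of $P^+$ along $\alpha$ is the same as a refinement of $P|_C$ together with sets $Z_{tt'}\in\mc B(C)$ satisfying \eqref{cover}. Under this correspondence, $Q^+=\beta\circ\hat Q$.

Let $p^+$ consist of $\alpha$ followed by $\beta^*((p')^+)$. By Fact~\ref{typefacts}(c),(d), each element of $\tp_{p^+}(C,P^+)$ tells us whether the corresponding $Z_{tt'}$ are closed, and it determines $\tp_{(p')^+}(C,Q^+)$. The possible values of $u$ form a computable set. So we can compute the set of all values \eqref{value}, which is $\tp_p(Y,P)$.
\end{proof}

\subsection{Uniform types}
\begin{proposition}\label{compute}
From a prefix $p$ over $I$ we can compute a finite set $\mc G$ of patterns over $I$, and a map that sends the profile of every $\mc G$-uniform Cantor set $(X,P)$ to $\tp_p(X,P)$.
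\end{proposition}
\begin{proof}
We use recursion on the length of $p$. We always put all point patterns into $\mc G$, so that every realized label is dense.

For length $0$, add the patterns of Lemma~\ref{atomic}. The profile then determines the realized labels and membership in $\Gamma_m$ for $m\ge2$. By density, $P^{-1}(H)$ is open if and only if it is $\emptyset$ or $X$.

Let $p$ begin with $\pi\colon J\to I$. For $\Theta\subseteq\Tp_{p'}$, put $\rho_\Theta(b)=(b,\Theta)$. Apply the recursion to the shorter prefixes $p'$ and $\rho_\Theta^*((p')^+)$, for all $\Theta$. Let $\mc F$ be the union of the resulting sets of patterns, closed under taking children. For an $\mc F$-uniform Cantor set $(C,Q)$, the profile determines computably both $\tp_{p'}(C,Q)$ and the types
\[
\mathsf{att}(C,Q,\Theta)=F_{p'}\bigl(\tp_{(p')^+}(C,\rho_\Theta\circ Q)\bigr).
\]
If $C$ is a singleton, then $\mathsf{att}(C,Q,\Theta)$ is computable from its label.

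Add to $\mc G$ all patterns $\pi T$ and $\pi(b;\mc S)$ and all members of $(\mc F\setminus\mc S)^\pi$, for $T\in\mc F$, $b\in J$ and $\mc S\subseteq\mc F$. Let $(X,P)$ be $\mc G$-uniform. By Propositions~\ref{unifsubset} and \ref{unifrefine}, its profile determines computably which profiles belong to $\mc F$-uniform refinements on $X$, and which belong to such refinements on nowhere dense Cantor subsets. The answers are the same for every nonempty clopen subset of $X$.

So we can compute from the profile the least $E\subseteq\Tp_{p'}$ with the following properties.
\begin{tfae}
\item $E$ contains $\tp_{p'}(X,Q)$ for every $\mc F$-uniform refinement $Q$ of $P$.
\item $E$ is closed under $+$.
\item $E$ contains $\mathsf{att}(C,Q,\Theta)$ whenever $\emptyset\ne\Theta\subseteq E$, the labeling $Q$ refines $P|_C$, and $C\subseteq X$ is a singleton or a nowhere dense Cantor set on which $Q$ is $\mc F$-uniform.
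\end{tfae}
We claim that $E=\tp_p(X,P)$.

For one inclusion, we show by induction on the generation of $E$ that each element is the type of a refinement of $P|_O$, for every nonempty clopen $O\subseteq X$. For (i) this holds because $O$ has the same profile as $X$. For (ii), split $O$ into two nonempty clopen sets.

For (iii), choose a corresponding $(C,Q)$ inside $O$, with the same label or profile. Partition $O\setminus C$ into a null family of clopen pieces. Its accumulation set is $C$, since $C$ is nowhere dense. By Fact~\ref{distribute}, assign members of $\Theta$ to the pieces so that each of them accumulates at all of $C$. Realize these types by induction, and apply Lemma~\ref{composition}.

For the other inclusion, fix a refinement $Q$ of $P$. In the rest of the proof, types are $p'$-types for $Q$. Call a clopen set \textbf{good} if all its nonempty clopen subsets have their types in $E$. Let $K$ be the complement of the union of all good sets. By compactness and (ii), every clopen set disjoint from $K$ is good. It therefore suffices to show that $K$ is empty.

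Suppose not. Partition $X\setminus K$ into a null family of clopen pieces. Their types lie in $E$. Let $Z_t$ be the accumulation set of the pieces of type $t$. Choose a clopen $O$ such that $O\cap K$ is a singleton or an $\mc F$-uniform Cantor set. Shrinking $O$, we may assume that each of the finitely many closed sets $Z_t$ either includes $O\cap K$ or is disjoint from it. Let $\Theta\subseteq E$ be the set of those $t$ for which the first alternative holds. We show that $O$ is good, which contradicts $O\cap K\ne\emptyset$.

Let $O'\subseteq O$ be nonempty and clopen, and put $C=O'\cap K$. We may assume $C\ne\emptyset$. All but finitely many pieces are included in $O'$ or disjoint from it. Only finitely many of the included pieces have a type outside $\Theta$, since otherwise they would accumulate in $C$. Remove these finitely many exceptional pieces from $O'$, obtaining a clopen set $O''\supseteq C$. The removed part is good, so by (ii) it suffices to show that the type of $O''$ lies in $E$.

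If $\Theta$ is empty, then $O''=C$ is open in $X$. It is thus an $\mc F$-uniform Cantor set. Its profile also belongs to a refinement on $X$, so (i) applies.

If $\Theta$ is nonempty, then the pieces in $O''$ form a $p'$-recurrent partition of $O''\setminus C$, in which every type in $\Theta$ accumulates at all of $C$. In particular, $C$ is nowhere dense. By Lemma~\ref{composition}, the type of $O''$ is $\mathsf{att}(C,Q,\Theta)$, and (iii) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Label $\C$ by the one-element set $\{a\}$. Given a prefix $p$, compute $\mc G$ by Proposition~\ref{compute}. Every nonempty open subset of $\C$ has shape $a$ and does not avoid $a$. By Lemma~\ref{compare}, $\C$ is $\mc G$-uniform with profile $(a,\{B\in\mc G\mid B\preceq a\})$. This profile is computable, and hence so is the $p$-type of $\C$. Fact~\ref{typefacts}(a) completes the proof.
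\end{proof}

\end{document}
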